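# Exact Gomory–Hu Trees in Max-Flow Time, Deterministically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Panigrahi gave a randomized reduction from $(1+\epsilon)$-approximate Gomory–Hu trees to maximum flow with polylogarithmic overhead. We give a deterministic reduction with polylogarithmic overhead that computes an exact Gomory–Hu tree of a weighted graph. Previous exact reductions for general weighted graphs, even randomized ones, had super-polylogarithmic overhead.

## 1. Introduction

Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges and positive weights, and let $\Delta=w_{\max}/w_{\min}$. A *Gomory–Hu tree* is a weighted tree on $V(G)$ such that, for all $u,v$, deleting a lightest edge of the $u$–$v$ path gives a minimum $(u,v)$-cut of $G$ whose value is that edge's weight. Gomory and Hu [GH] construct one with $n-1$ max-flows. Throughout, $\tilde O$ hides powers of $\log n$.

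### Previous results

Li and Panigrahi [LP21] compute a $(1+\epsilon)$-approximate tree in randomized near-linear time plus max-flow calls of near-linear total size. Li, Nanongkai, Panigrahi and Saranurak [LNPS] later achieved this approximation in randomized $\tilde O(m\,\mathrm{poly}(1/\epsilon))$ time.

For exact trees and polynomially bounded weights, the best known bounds are as follows.

| Reference | Type | Bound |
|---|---|---|
| Abboud et al. [AKL+22], Zhang [Z] | randomized | $\tilde O(n^2)$ time |
| Abboud, Li, Panigrahi, Saranurak [ALPS] | randomized | $\tilde O(1)$ max-flows plus $\tilde O(m)+n^{1+o(1)}$ time |
| Abboud et al. [AKL+25] | deterministic | $m^{1+o(1)}$ time, with $m^{o(1)}$ overhead over max-flow |

The preprint [PKYY] announces a randomized reduction of total size $\tilde O(m)$ for unweighted graphs, but $\tilde O(n^2)$ for weighted graphs. The preprint [PY] gives a deterministic reduction that also needs expander decomposition. It asks whether there is a deterministic reduction to max-flow with total instance size and additional time $\tilde O(m)$.

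### New result

We answer this question affirmatively, even for weighted graphs.

**Theorem 1.** *A deterministic algorithm computes an exact Gomory–Hu tree in $\tilde O(m\log(n\Delta))$ time plus max-flow calls on undirected graphs with a total of $\tilde O(n\log(n\Delta))$ vertices and $\tilde O(m\log(n\Delta))$ edges.*

Arithmetic on weights has unit cost. Each flow instance has $O(n)$ vertices and $O(m)$ edges. If the input weights are polynomially bounded integers, then so are all capacities.

Theorem 1 removes both the approximation and the randomness from [LP21]. It also removes the subpolynomial overheads of [ALPS] and [AKL+25]. With current flow algorithms the total time is still $m^{1+o(1)}$, but every super-polylogarithmic factor now comes from max-flow itself. Our polylogarithmic factors are large, and we do not optimize them. Section 9 extends the theorem to weighted hypergraphs of constant rank.

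### Approach

The algorithms in the table use *guide trees*, which the desired cuts cross at most $k$ times. Their cost is exponential in $k$, so they need $k=O(1)$. This requires an expensive Steiner tree packing.

Our main technical result (Theorem 5) finds minimal minimum cuts at a cost *polynomial* in the crossing number. A polylogarithmic crossing number therefore suffices, and a few max-flows achieve it.

The key step is a tournament on blocks of vertices. For a fixed vertex $c$ and any two blocks, at most one of their two isolating cuts contains $c$. This lets us either discard half the blocks or find a long chain of cuts along which to divide the graph.

## 2. Preliminaries

Let $\ell=\lceil\log_2 n\rceil$ and $\eta=\lceil m/n\rceil$, where $n\ge2$ and $m$ always refer to the input. In Sections 2–7, $G=(V,E)$ may be any contraction of the input.

The *size* of a graph is $\|G\|=|E|+\eta|V|$. Let $\mathrm{vol}(X)=\sum_{x\in X}(\deg x+\eta)$, where $\deg$ counts edges and ignores weights. The *cost* of a computation is the total size of its flow instances plus its other running time. For Theorem 1 it suffices to achieve cost $\tilde O(m\log(n\Delta))$.

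Let $d(X)$ be the weight of the edges leaving $X$. Then $d(X)+d(Y)$ is at least each of
$$d(X\cap Y)+d(X\cup Y)\qquad\text{and}\qquad d(X\setminus Y)+d(Y\setminus X).$$
These inequalities are submodularity and posimodularity. A set $X$ *splits* $B$ if both $B\cap X$ and $B\setminus X$ are nonempty.

For disjoint nonempty $P,R$, let $M(P,R)$ be the unique inclusion-minimal minimizer of $d(X)$ subject to $P\subseteq X\subseteq V\setminus R$. One max-flow computes it. Write $\lambda(u,v)=d(M(u,v))$ and $\lambda(v,v)=\infty$. For every $\theta$, the relation $\lambda(u,v)\ge\theta$ is an equivalence relation. A set is *$\theta$-connected* if all its pairs satisfy this relation.

**Lemma 2.** *Let $X=M(P,R)$ and $X'=M(P',R')$.*

- *(a) If $P'\subseteq X$ and $X'\cap R=\emptyset$, then $X'\subseteq X$.*
- *(b) If $P\cap X'=P'\cap X=\emptyset$, then $X\cap X'=\emptyset$.*
- *(c) $M(P,R)$ is unchanged if we enlarge $P$ within $X$, enlarge $R$ outside $X$, or contract sets that $X$ does not split.*

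*Proof.* (a) The set $X\cup X'$ is feasible for $(P,R)$, so submodularity gives $d(X\cap X')\le d(X')$. Since $X\cap X'$ is feasible for $(P',R')$, it equals $X'$.

(b) The sets $X\setminus X'$ and $X'\setminus X$ are feasible for the respective problems. By posimodularity both are optimal, so $X\setminus X'=X$.

(c) The feasible family shrinks and still contains $X$. ∎

For a root $s$, write $S_v=M(v,s)$. By (a), $u\in S_v$ implies $S_u\subseteq S_v$. Together with (b), this shows that the sets $S_v$ form a laminar family.

We use three known deterministic tools.

**Fact A (isolating cuts [LP20, AKT21]; minimal version as in [LP21]).** Given disjoint nonempty sets $B_1,\dots,B_k$ with $k\ge2$, the pairwise disjoint sets $M(B_i,\bigcup_{j\ne i}B_j)$ can all be computed at cost $\tilde O(\|G\|)$. This is the usual statement after contracting each $B_i$.

**Fact B (dynamic trees [ST]).** The first edges, last edges and values of the paths in a path decomposition of a flow can be listed in near-linear time.

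**Fact C (Ding and Li [DL, §4.1], building on [HLRW]).** Let $H$ have $k$ vertices, polynomially bounded weights, and total weight at most $\alpha\delta k$, where $\delta>0$ and $\alpha\le\mathrm{polylog}\,k$. In near-linear time one can partition $V(H)$ into clusters with the following properties, for parameters $\sigma,1/\gamma\le\mathrm{polylog}\,k$.

- The edges between clusters weigh at most $\delta k/50$ in total.
- If $d_H(X)\le\alpha\delta$ and $X$ splits a cluster $C$, then $\min(|C\cap X|,|C\setminus X|)\le\sigma$, and $X$ cuts weight at least $\gamma\alpha\delta$ inside $H[C]$.

## 3. An order that small cuts rarely cross

Given a linear order on $A\subseteq V$, let $\mathrm{cr}(X)$ be the number of consecutive pairs that $X$ splits. Deleting elements from the order cannot increase $\mathrm{cr}(X)$. Also, $X$ splits at most $\mathrm{cr}(X)$ members of any family of disjoint intervals.

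**Lemma 3.** *There is an integer $L=\mathrm{polylog}\,n$ with the following property. Given $\theta>0$ and a $\theta$-connected set $A$, at cost $\tilde O(\|G\|)$ we can order $A$ so that $\mathrm{cr}(X)\le L$ whenever $d(X)<2\theta$.*

*Proof.* We build a tree on $A$ in rounds, maintaining a set $R$ of representatives. Initially $R=A$. Suppose $k=|R|\ge2$, and give the representatives distinct labels of $b=\lceil\log_2k\rceil$ bits.

For each bit $j$, join a new source to the representatives with bit $0$ and a new sink to those with bit $1$. All new edges have capacity $\theta$. Let $F_j$ be the max-flow value, and let $X_j\subseteq V$ be the source side of a minimum cut. We claim that
$$\sum_jF_j\ge\theta k/2.$$

Let $g$ count the representatives whose new edge is cut for no $j$. Then
$$\sum_jF_j\ge\theta(k-g)+\sum_jd(X_j).$$
This proves the claim if $g\le1$. Otherwise these $g$ vertices lie in distinct cells of the common refinement of the cuts $X_j$. Each such cell has boundary at least $\theta$, and each edge leaves at most two cells. Hence $\sum_jd(X_j)\ge\theta g/2$, and the claim follows.

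Decompose the largest of the $b$ flows by Fact B. Replace each path by an edge between its first and last representatives, weighted by the path's value, and merge parallel edges. This gives a bipartite graph $H$ on $R$ with weighted degrees at most $\theta$, total weight at least $\theta k/(2b)$, and
$$d_H(X\cap R)\le d(X)\quad\text{for all }X\subseteq V.$$
Round its weights down to multiples of $\theta/(kb)$. There are at most $k^2/4$ edges, so weight at least $\theta k/(4b)$ remains. After scaling, the weights are integers at most $kb$.

Apply Fact C with $\delta=\theta/b$ and $\alpha=2b$. Weight at least $\theta k/(5b)$ lies inside clusters, so at least $2k/(5b)$ vertices lie in nonsingleton clusters. There are therefore at most $(1-1/(5b))k$ clusters. Add to the tree an arbitrary path through each cluster, and keep one representative per cluster. Tree edges need not be edges of $G$.

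A set $X$ with $d(X)<2\theta$ splits at most $1/\gamma$ clusters, and cuts at most $2\sigma$ path edges in each. After $O(\ell^2)$ rounds we have a spanning tree on $A$ in which every such $X$ cuts $\mathrm{polylog}\,n$ edges. Output a preorder of this tree. It is a subsequence of an Euler tour, so $\mathrm{cr}(X)$ is at most twice the number of cut tree edges. ∎

## 4. Finding the cuts that contain a given vertex

Fix a root $s$, an ordered set $A$, and an integer $L\ge1$. To *offer* a set $Z$ to a vertex $v$, where $v\in Z$ and $s\notin Z$, means to record the pair $(d(Z),|Z|)$ at $v$. If $S_v$ is ever offered to $v$, then it is the lexicographically smallest offer, and no other set attains the same pair.

Let $\emptyset\ne X\subseteq Y\subseteq V\setminus\{s\}$ and $Q\subseteq A\cap Y$. A *target* of $(X,Y,Q)$ is a vertex $v\in Q$ with
$$X\subseteq S_v\subseteq Y\qquad\text{and}\qquad\mathrm{cr}(S_v)\le L.$$

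**Lemma 4.** *A deterministic procedure $\mathrm{Search}(X,Y,Q)$ offers $S_v$ to every target $v$, at cost $(L\ell)^{O(1)}\mathrm{vol}(Y)$. Every offered set contains $X$ and lies in $Y$.*

### The procedure

Set
$$D=12(2L+1)\ell,\qquad t=3D(L+1),\qquad N=2(2L+1)t.$$
Contract $X$ to a vertex $c$, contract $V\setminus Y$ to $s$, and merge parallel edges. Write $M'$ for $M$ in this graph, and identify its vertex sets with their preimages in $V$. By Lemma 2(c), every target satisfies $S_v=M'(v,s)$. The vertex $c$ is free to lie on either side of a cut unless it is named as a source.

Calls with $Q=\emptyset$ are skipped.

1. Offer $M'(c,s)$ to every vertex of $Q\cap X$, and delete these vertices from $Q$. If now $|Q|\le N$, offer $M'(\{c,v\},s)$ to each $v\in Q$ and stop.

2. Divide $Q$ into $N$ intervals $B_1,\dots,B_N$, called blocks, whose sizes differ by at most one. Compute $Z_i=M'(B_i,s)$. If $c\in Z_i$, offer $Z_i$ to every vertex of $B_i$.

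3. For each pair $i\ne j$, compute $M'(B_i,B_j\cup\{s\})$ and $M'(B_j,B_i\cup\{s\})$. These sets are disjoint by Lemma 2(b). We can therefore orient every pair so that
$$i\to j\quad\text{implies}\quad c\notin M'(B_i,B_j\cup\{s\}).$$

4. Call an arc $i\to j$ *bad* unless $Z_j\subsetneq Z_i$. Call $i$ *live* if $c\in Z_i$ and at most $L$ bad arcs leave $i$. If fewer than $N/2$ indices are live, call $\mathrm{Search}(X,Y,\bigcup_{i\text{ live}}B_i)$ and stop.

5. Otherwise consider the undirected graph of bad arcs on the live indices. Every subgraph has average degree at most $2L$, so repeatedly choosing a minimum-degree vertex gives an independent set of size $N/(2(2L+1))=t$. Relabel the blocks so that this set is $\{1,\dots,t\}$ and
$$c\in Z_1\subsetneq Z_2\subsetneq\dots\subsetneq Z_t,\qquad i\to j\ \text{ for all } j<i\le t.$$

6. Divide the middle third of $\{1,\dots,t\}$ into $D$ windows of $L+1$ consecutive indices. Choose the window $\{a,\dots,a+L\}$ minimizing $\mathrm{vol}(Z_{a+L}\setminus Z_a)$. Put
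$$Q_{\rm in}=(Q\cap Z_{a+L})\setminus\bigcup_{a+L<i\le t}B_i,\qquad Q_{\rm out}=Q\setminus Q_{\rm in}.$$
Call $\mathrm{Search}(X,Z_{a+L},Q_{\rm in})$ and $\mathrm{Search}(Z_a,Y,Q_{\rm out})$.

### Correctness

Every offered set lies between $X$ and $Y$ by construction. We show that each target either receives $S_v$ or is a target of a child call.

Targets handled in Step 1 receive $S_v$ by Lemma 2(c). Consider any other target $v$, say $v\in B_i$. We need two observations.

**(I)** *If $i\to j$, then $S_v$ meets $B_j$.* Otherwise Lemma 2(a) gives $S_v\subseteq M'(B_i,B_j\cup\{s\})$. This is impossible, because the first set contains $c$ and the second does not.

**(II)** *If $c\in Z_j$ and $v\notin Z_j$, then $S_v$ meets $B_j$.* Otherwise Lemma 2(b) makes $S_v$ and $Z_j$ disjoint, although both contain $c$.

Lemma 2(a) gives $S_v\subseteq Z_i$, so $c\in Z_i$. If $S_v=Z_i$, Step 2 offers it. Assume then that $S_v\subsetneq Z_i$.

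The set $S_v$ splits at most $L$ blocks. By (I), all but at most $L$ out-neighbors $j$ of $i$ therefore satisfy $B_j\subseteq S_v$. For these $j$, Lemma 2(a) gives $Z_j\subseteq S_v\subsetneq Z_i$. Hence $i$ is live. If Step 4 recurses, $v$ remains a target.

Suppose Step 6 recurses. If $v\in Q_{\rm in}$, then $S_v\subseteq Z_{a+L}$ by Lemma 2(a), so $v$ is a target of the first child.

If $v\in Q_{\rm out}$, then either $v\notin Z_{a+L}$ or $a+L<i\le t$. By (II) or (I), respectively, $S_v$ meets all $L+1$ blocks of the window. It splits at most $L$ of them, so it contains one of them, say $B_j$. Lemma 2(a) gives $Z_a\subseteq Z_j\subseteq S_v$. Thus $v$ is a target of the second child.

### Cost

Every child omits at least $t/3$ blocks. In Step 4 it omits more than $N/2$. In Step 6, $Q_{\rm in}$ omits the last third of the chain and $Q_{\rm out}$ omits the first third.

Each block has at least $|Q|/(2N)$ vertices. So each child has at most
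$$\Bigl(1-\frac{t}{6N}\Bigr)|Q|=\Bigl(1-\frac{\ell}{D}\Bigr)|Q|$$
candidates, and the recursion depth is at most $D$.

The graph of a call has size $O(\mathrm{vol}(Y\setminus X)+\eta)$. It is built from its parent's graph in near-linear time. The initial graph is built from the adjacency lists of $Y$.

In Step 6, the sets $Z_{a+L}\setminus Z_a$ of the $D$ windows are disjoint subsets of $Y\setminus X$. The chosen window therefore satisfies
$$\mathrm{vol}(Z_{a+L}\setminus X)+\mathrm{vol}(Y\setminus Z_a)\le(1+1/D)\,\mathrm{vol}(Y\setminus X).$$
Hence, at any depth, these volumes sum to at most $e\cdot\mathrm{vol}(Y)$, where $Y$ now refers to the initial call.

The candidate sets at one depth are disjoint and nonempty, so the additive terms $\eta$ sum to at most $\eta|Q|\le\mathrm{vol}(Y)$. Each call performs $O(N^2)$ max-flows. The total cost is $\tilde O(N^2D\,\mathrm{vol}(Y))$, which proves Lemma 4. ∎

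## 5. Finding all cuts of low crossing number

**Theorem 5.** *Given $s$, an ordered set $A$, and $L\ge1$, a deterministic algorithm of cost $(L\ell)^{O(1)}\|G\|$ offers $S_v$ to every $v\in A\setminus\{s\}$ with $\mathrm{cr}(S_v)\le L$. All offers come from top-level calls $\mathrm{Search}(\{c\},Y,Q)$, and the sum of $\mathrm{vol}(Y)$ over these calls obeys the same bound.*

*Proof.* Take the first $h=3L\ell$ primes. Let $q=O(h\log h)$ be the largest, and set $K=8\ell hq$. We work in rounds on a set $A'$, initially $A\setminus\{s\}$.

In one round, do the following for every power of two $k\le|A'|$ and each of the $h$ primes $p$.

1. Divide $A'$ into consecutive blocks of $k$ vertices, with the last possibly shorter. Number the blocks. Call the first vertex of each block an *anchor*.
2. For each residue modulo $p$, apply Fact A to $\{s\}$ and the blocks whose numbers have that residue. This gives each block $B$ a region $Y_B\supseteq B$.
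3. If $Y_B$ contains more than $K$ anchors, mark every vertex of $B$ as *deferred*. Otherwise call $\mathrm{Search}(\{c\},Y_B,B)$ for every anchor $c\in Y_B$.

The next round uses the vertices that were deferred at least once.

*Cost.* Fix $k$ and $p$. Regions of one residue are disjoint, so each vertex lies in at most $q$ regions. The calls to Search thus have total volume at most $Kq\,\mathrm{vol}(V)$.

There are at most $2|A'|/k$ anchors. So at most $2q|A'|/(kK)$ blocks are deferred, and they contain at most $2q|A'|/K$ vertices. There are at most $2\ell h$ pairs $(k,p)$, so a round defers at most $|A'|/2$ vertices. Hence there are at most $\ell+1$ rounds, and Lemma 4 gives the cost bound.

*Correctness.* Suppose $\mathrm{cr}(S_v)\le L$, and consider the round in which $v\in A'$ is not deferred. The set $S_v\cap A'$ consists of at most $\lfloor L/2\rfloor+1\le L$ maximal intervals. Choose $k$ so that the longest has length in $[k,2k)$. Then $S_v$ contains an anchor $c$ and meets at most $3L$ blocks.

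Let $B$ be the block containing $v$. A nonzero difference of block numbers has at most $\ell$ prime divisors. Since $(3L-1)\ell<h$, some prime $p$ gives $B$ a residue different from that of every other block meeting $S_v$.

For this $p$, Lemma 2(a) gives $S_v\subseteq Y_B$. The call $\mathrm{Search}(\{c\},Y_B,B)$ is therefore made, and $v$ is one of its targets. ∎

## 6. All minimal cuts from one root

In this section and the next, $U\subseteq V$ is a set of at least two terminals whose pairwise connectivities lie in $[w_{\min},nw_{\max}]$. These weights refer to the input graph. We take $L$ from Lemma 3.

**Lemma 6.** *Given $s\in U$, at cost $\tilde O(\|G\|\log(n\Delta))$ we can compute the inclusion forest of $\mathcal L=\{S_v:v\in U\setminus\{s\}\}$, the cut value of each member, and the smallest member containing each $x\in V$, if there is one.*

*Proof.* For $\theta=w_{\min},2w_{\min},4w_{\min},\dots$, maintain the $\theta$-connected set
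$$A=\{v\in U:\lambda(s,v)\ge\theta\}.$$
Apply Lemma 3 and then Theorem 5. A vertex $v\in A\setminus\{s\}$ receives an offer of value below $2\theta$ exactly when $\lambda(s,v)<2\theta$, and in that case it receives $S_v$. Remove these vertices and double $\theta$. After $O(\log(n\Delta))$ phases we know every pair $(d(S_v),|S_v|)$.

It remains to recover the sets. Assign each $v$ to a top-level call $\mathrm{Search}(\{c\},Y,Q)$ that made its best offer. The sets assigned to one call all contain $c$, so by laminarity they form a chain. Sort them by cardinality and remove duplicates.

Recover each chain by bisection, starting from the bounds $X=\{c\}$ and $Y$. The median member is $S_v=M(X\cup\{v\},V\setminus Y)$. Compute it with $X$ and $V\setminus Y$ contracted. Then recurse on the smaller members with bounds $(X,S_v)$, and on the larger members with bounds $(S_v,Y)$.

The two subproblems have disjoint sets of uncontracted vertices, so the whole bisection costs $\tilde O(\mathrm{vol}(Y))$. It gives, for every $x\in Y$, the first member of the chain containing $x$, if any.

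Finally, for each $x$, list the first two members containing $x$ in every chain, or as many as exist. The volume bound in Theorem 5 bounds the total length of these lists. Members of $\mathcal L$ containing $x$ are nested, so their cardinalities distinguish them. The two smallest appear in the list of $x$ once for every chain to which they belong. We can thus name them consistently, by their cardinality and the first such chain. For a terminal $x=v$, these two sets are $S_v$ and its parent, if it has one. ∎

## 7. Choosing the root

Call an equivalence class of $U$ under $\lambda(u,v)\ge\tau$ *big* if it has more than $3|U|/4$ vertices. Let $\tau^*$ be the largest $\tau$ that has a big class. For $\tau\le\tau^*$, denote the unique big class by $C_\tau$.

The idea of choosing the root in $C_{\tau^*}$ comes from [AKL+25], which finds it using expander decompositions. We find it with a knockout tournament along our order.

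**Lemma 7.** *A vertex of $C_{\tau^*}$ can be found at cost $\tilde O(\|G\|\log(n\Delta))$.*

*Proof.* Start with $\theta=w_{\min}$ and $A=C_\theta=U$. Given $\theta\le\tau^*$ and $A=C_\theta$, one phase determines
$$\tau=\min(2\theta,\tau^*)\qquad\text{and}\qquad C=C_\tau\subseteq A.$$
If $\tau<2\theta$, we return any vertex of $C$. Otherwise we continue with $2\theta$ and $C$. It suffices to implement a phase at cost $\tilde O(\|G\|)$.

Order $A$ by Lemma 3. Set $K=8L\ell$, take the first $h=K\ell$ primes, and let $q$ be the largest. Starting from $R=A$, repeat the following while $|R|>12\ell hq$.

1. Number the vertices of $R$. For each of the primes and each of its residue classes $R'\subseteq R$, use Fact A to compute $M(v,R'\setminus\{v\})$ for all $v\in R'$. Let $\mu(v)$ be the least cut value found for $v$.
2. Pair consecutive vertices of $R$, discarding one leftover vertex if necessary. From each pair keep a vertex with the larger value of $\mu$.

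We claim that the final set $R$ meets $C$. For the analysis, fix $z\in C$ and put $T_v=M(v,z)$ for $v\in A\setminus C$. These sets form a laminar family. Each has value below $\tau$, so it avoids $C$ and has crossing number at most $L$.

Consider one iteration. A vertex $u\in C\cap R$ has $\mu(u)\ge\tau$ unless it is the only vertex of $C$ in one of its residue classes. There are at most $hq$ such exceptional vertices.

If $v\in R\setminus C$ and $|T_v\cap R|\le K$, then some prime separates $v$ from all other vertices of $T_v\cap R$, because $(K-1)\ell<h$. In that case $\mu(v)\le d(T_v)<\tau$.

So if $v\notin C$ defeats a nonexceptional $u\in C$, their pair is split by a maximal set $T_{v'}$ containing more than $K$ vertices of $R$. These maximal sets are disjoint, so there are at most $|R|/K$ of them. Each splits at most $L$ pairs. The surviving set $R^+$ therefore satisfies
$$|C\cap R^+|\ge\frac{|C\cap R|-1}{2}-hq-\frac{L|R|}{K},\qquad |R^+|\le\frac{|R|}{2}.$$
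The fraction of vertices belonging to $C$ drops by at most
$$\frac{1+2hq}{|R|}+\frac{2L}{K}\le\frac1{2\ell}.$$
This fraction starts above $3/4$, and there are at most $\ell$ iterations. The claim follows.

For each of the $\mathrm{polylog}\,n$ survivors $r$, run Theorem 5 on $A$ with root $r$. This gives $\min(\lambda(r,v),2\theta)$ for every $v\in A$. Let $\tau(r)$ be the largest $\tau'\le2\theta$ such that more than $3|U|/4$ vertices $v\in A$ satisfy $\lambda(r,v)\ge\tau'$.

Then $\tau(r)\le\tau$, with equality exactly when $r\in C$. A survivor maximizing $\tau(r)$ therefore reveals both $\tau$ and $C$. ∎

## 8. Proof of Theorem 1

We recall the construction of Gomory and Hu [GH]. It maintains a tree $T$ whose nodes are the parts of a partition of the input vertices, starting with a single part. The auxiliary graph $G_U$ of a part $U$ is obtained by contracting, for each component of $T-U$, the union of its parts.

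A step chooses $u,v\in U$ and any minimum $(u,v)$-cut in $G_U$. It splits $U$ along the cut, joins the two new parts by an edge weighted by the cut value, and attaches each old neighbor to the part on its side. Any sequence of steps that ends in singleton parts gives a Gomory–Hu tree.

We proceed in rounds. In each round, for every nonsingleton part $U$, apply Lemma 7 to $(G_U,U)$ to obtain a root $s$. Then apply Lemma 6 to obtain $\mathcal L$, and split $U$ along all members of $\mathcal L$. The lemmas apply because $G_U$ is connected and its terminals keep their original weighted degrees.

**The splits are valid.** Process $\mathcal L$ in order of increasing cardinality. When $S_v$ is reached, no earlier member contains $v$, so $v$ and $s$ are still in the same part. That part's auxiliary graph is $G_U$ with the maximal earlier members contracted. By laminarity $S_v$ splits none of them, so it is still a minimum $(v,s)$-cut. Splitting one part does not change the auxiliary graphs of the others.

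The new parts are $\{s\}$ and
$$P_S=\{v\in U\setminus\{s\}:S_v=S\},\qquad S\in\mathcal L.$$
They are joined as in the inclusion forest, with $\{s\}$ as the root. An old neighbor attaches to the part of the smallest member containing its contracted vertex, or to $\{s\}$ if there is none. Lemma 6 supplies exactly this information.

**There are $O(\log n)$ rounds.** We show that $|P_S|\le3|U|/4$. If $d(S)<\tau^*$, then $P_S$ avoids $C_{\tau^*}$, so $|P_S|<|U|/4$.

Suppose $d(S)\ge\tau^*$. Any two distinct vertices of $P_S$ have connectivity strictly greater than $d(S)$. Otherwise, take the side $Y$ not containing $s$ of a cut of value at most $d(S)$ that separates them, and name them so that $u\in Y$ and $v\notin Y$. Then $Y$ is a minimum $(u,s)$-cut, so $v\in S=S_u\subseteq Y$, a contradiction. By the maximality of $\tau^*$, it follows that $|P_S|\le3|U|/4$.

**The auxiliary graphs of one round have total size $O(m\log n)$.** A bound of this kind appears in [AKT20]; we include a proof. The graphs have at most $3n$ vertices in total. Root $T$ and take a heavy-path decomposition.

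An input edge $xy$ survives in $G_U$ only when $U$ lies on the tree path between the parts of $x$ and $y$. At all but $O(\log n)$ nodes of this path, the two path neighbors are the parent and the heavy child. At such a node, $xy$ joins the two corresponding contracted vertices, and all edges of this type merge into one. So there are $O(m\log n+n)$ edges in total.

We list the $O(\log n)$ other occurrences of each edge explicitly, and compute the merged weights by prefix sums along heavy paths. This constructs all auxiliary graphs in $\tilde O(m)$ time.

By Lemmas 6 and 7, each round costs $\tilde O(m\log(n\Delta))$. Summing over the $O(\log n)$ rounds proves Theorem 1. ∎

## 9. Weighted hypergraphs

In a hypergraph, let $d(X)$ be the total weight of the hyperedges that $X$ splits.

**Corollary 8.** *For every constant $r$, Theorem 1 holds for connected weighted hypergraphs with $m$ hyperedges of size at most $r$, using directed max-flow instances.*

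*Proof.* The function $d$ is symmetric and submodular, so Lemma 2 and the Gomory–Hu construction remain valid [GR]. One directed max-flow of linear size computes $M(P,R)$ [La], and Fact A holds for hypergraphs [CQ]. The vertex bound in the corollary counts hypergraph vertices only; the flow networks have two further vertices per hyperedge. After merging duplicate hyperedges, connectivities are at most $n^rw_{\max}$, so there are still $O(\log(n\Delta))$ phases. Only two other steps use the fact that the input is a graph.

For Lemma 3, replace each hyperedge by a star on its vertices, giving every star edge the hyperedge's weight. The resulting cut function satisfies $d\le d^*\le rd$. Run the proof on this graph with $\alpha=2rb$. The order then has polylogarithmic crossing number for every $X$ with $d^*(X)<2r\theta$, which includes every $X$ with $d(X)<2\theta$.

For the size bound in Section 8, a hyperedge survives only on the subtree of $T$ spanned by its vertices. This subtree is a union of fewer than $r$ paths. At all but $O(r\log n)$ of its nodes, the hyperedge becomes an ordinary edge between the parent and the heavy child. The same counting and construction therefore apply. ∎
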